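# A single-exponential inverse theorem for the Gowers norms on all finite abelian groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Jamneshan–Tao conjecture with effective bounds. On any finite abelian group, a 1-bounded function with $U^{k+1}$ norm at least $\delta$ has correlation at least $\delta^{2^{k+1}}/2$ with a nilsequence of degree $k$, dimension $\delta^{-O_k(1)}$ and Lipschitz norm $\exp(\delta^{-O_k(1)})$. We also prove the Tao–Ziegler inverse theorem over $\mathbb F_p^n$ with a single-exponential bound, for every $p$ and $k$.

## 1. Results

Let $G$ be a finite abelian group, $\mathbb D$ the closed unit disc, $\mathbb T=\mathbb R/\mathbb Z$, and $\mathcal C$ complex conjugation. An $n$-cube in $G$ is a map $c:v\mapsto x+v\cdot h$ on $\{0,1\}^n$, and $\|f\|_{U^n}^{2^n}=\mathbb E_c\prod_v\mathcal C^{|v|}f(c_v)$.

A *nilmanifold of degree $\le s$* is a quotient $X=L/\Gamma$ of a connected, simply connected Lie group by a lattice. It comes with a filtration $L=L_0=L_1\ge\dots\ge L_{s+1}=\{1\}$ by connected rational subgroups and an adapted Mal'cev basis. We use the right-invariant metric that makes this basis orthonormal. We say $X$ has *complexity $\le M$* if $\dim X\le M$ and the structure constants have height at most $e^M$.

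The cubes of $X$ are the images of the Host–Kra cubes of $L$. A *morphism* is a map that preserves cubes. A *nilsequence* of degree $\le s$ and complexity $\le M$ is a function $F\circ\pi$, where $\pi:G\to X$ is a morphism into such an $X$ and $\|F\|_{\rm Lip}\le e^M$.

**Theorem A.** For each $k\ge1$ there is an effective $C=C(k)$ such that the following holds for every finite abelian group $G$, every $f:G\to\mathbb D$ and every $0<\delta\le1/2$.

1. If $\|f\|_{U^{k+1}}\ge\delta$, there is a nilsequence $\psi:G\to\mathbb D$ of degree $\le k$ and complexity $\le\delta^{-C}$ with $|\mathbb E f\bar\psi|\ge\delta^{2^{k+1}}/2$.
2. In all cases, there is such a nilsequence with $\|f-\psi\|_{U^{k+1}}\le\delta$.

**Theorem B.** Let $p$ be any prime, $k\ge1$ and $0<\delta\le1/2$. If $f:\mathbb F_p^n\to\mathbb D$ has $\|f\|_{U^{k+1}}\ge\delta$, there is a non-classical polynomial $P:\mathbb F_p^n\to\mathbb T$ of degree $\le k$ with
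$$|\mathbb E_x f(x)e(-P(x))|\ge\exp(-\delta^{-C(k,p)}).$$

The dimension in Theorem A(2) must be a power of $1/\delta$ already for $k=1$. Indeed, the majority function on $\mathbb F_2^D$ has Fourier coefficients of order $D^{-1/2}$ at $D$ independent characters.

### Previous results

Qualitative inverse theorems are due to Green–Tao–Ziegler for cyclic groups [GTZ], Bergelson–Tao–Ziegler and Tao–Ziegler for $\mathbb F_p^n$ [TZ], and Jamneshan–Shalom–Tao for groups of bounded exponent [JST]. Jamneshan and Tao [JT] conjectured that nilsequences suffice on all finite abelian groups. Candela, González-Sánchez and Szegedy recently proved this without bounds [CGS1]. They had asked for an effective theorem on general groups in [CGS3].

The known quantitative theorems restrict either the order or the group.

- **General groups.** Bounds are known for $U^3$ (Green–Tao, Jamneshan–Tao [JT]) and for $U^4$ (Milićević [Mi2]).
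- **Cyclic groups, all orders.** Manners gave the first bounds [Ma]. Leng, Sah and Sawhney gave quasipolynomial bounds [LSS].
- **$\mathbb F_p^n$ with $p>k$.** Gowers and Milićević gave the first bounds. Milićević gave quasipolynomial bounds [Mi1].
- **Low characteristic.** Bounds are known for $U^4$ (Tidor; now polynomial, by Green and Peluse [GP]) and for $U^5,U^6$ over $\mathbb F_2$ [Mi3].

To my knowledge, no bound was known beyond $U^4$ on general groups, or beyond $U^6$ on $\mathbb F_2^n$. Theorems A and B remove both restrictions. They do not improve the quasipolynomial and polynomial bounds in the special cases above.

### Method

We assume no inverse theorem beyond $U^2$. Section 6 shows, with polynomial losses, that $f$ correlates with a function whose multiplicative derivatives all have lower order. Sections 3–5 show that a phase is built from nilsequences if its cube derivative is determined by a nilmanifold, again at polynomial cost in dimension. The main new tool is a *model* that reproduces the cube statistics of a morphism. It is built in one descent through the degrees, with no iterated regularisation.

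Several ideas are borrowed: the derivative trick of Bogdanov and Viola, pairwise independent sampling as in Goldreich–Levin, Tao's uniformly almost periodic functions, and the tricubes of [ACS]. We use Gowers's Cauchy–Schwarz and graph arguments [Go], the latter in the spirit of Milićević's abstract Balog–Szemerédi–Gowers theorem. Lemma 3 adapts the orbit functions of [CGS1].

## 2. Preliminaries

Constants depend only on $k$, and all degrees are at most $k$. Complexity parameters may be assumed large. A quantity is *bounded* if it is at most $\exp(\mathrm{poly}(M))$, and $B$ denotes such a quantity. We freely project functions radially onto $\mathbb D$ and extend Lipschitz functions from subsets.

Write $du(c)=\sum_v(-1)^{|v|}u(c_v)$. A map $u$ is a *polynomial of degree $\le s$* if $du=0$ on all $(s+1)$-cubes. The *root* of a cube is its value at $0$.

A *free nilspace* is a product of copies of $\mathbb Z$ and $\mathbb R$, each with a positive integer weight. Its cubes are the maps whose coordinates of weight $i$ have degree $\le i$ in $v$. Mal'cev coordinates identify $L$ and $\Gamma$ with free nilspaces.

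### Nilmanifold geometry

Let $X$ have degree $\le s$ and complexity $\le M$. Its *vertical torus* is $Z=L_s/(L_s\cap\Gamma)$, and $\bar X=X/Z$ has degree $\le s-1$. A *vertical character* of frequency $\lambda\in\widehat Z$ is a function with $\Phi(x+z)=e(\lambda z)\Phi(x)$.

We use the following standard estimates; see [GT, Appendix A], and the appendices of [Le, LSS] for the dependence on dimension. They follow from Cramer's rule and the Baker–Campbell–Hausdorff formula, which has $O(1)$ terms here. Let $K\le Z$ be the annihilator of a set of bounded frequencies.

**(G1)** The quotient $X/K$, and products of $\mathrm{poly}(M)$ such nilmanifolds, have complexity $\mathrm{poly}(M)$. The diameter and the inverse injectivity radius are bounded. Group operations, and homomorphisms of bounded height, are $B$-Lipschitz on bounded sets. At each scale $\exp(-\mathrm{poly}(M))$ there is a partition of unity of bounded size and Lipschitz norm.

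**(G2)** A $B$-Lipschitz function is approximated to any accuracy $\exp(-\mathrm{poly}(M))$ by a sum of vertical characters whose number, frequencies and Lipschitz norms are bounded. For bounded $\lambda$ there are boundedly many $B$-Lipschitz vertical characters $\Psi_{\lambda,j}$ of frequency $\lambda$ with $\sum_j|\Psi_{\lambda,j}|^2=1$.

**(G3)** Let $n=O(1)$. The lifts to $X$ of an $n$-cube of $X/K$ form a torsor for the $K$-valued polynomials of degree $\le s$. A cube within $\theta$ of the image of a cube $q$ has a lift within $B\theta$ of $q$. The same holds for morphisms from $\mathbb Z^n$, with distances measured on a fixed large box. Each vertex of an $(s+1)$-cube is a $B$-Lipschitz function of the others.

For (G3), the configuration spaces are subnilmanifolds of complexity $\mathrm{poly}(M)$ in powers of $X$, and the maps between them come from homomorphisms of bounded height.

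### Nilspaces

We use the basic theory of compact nilspaces of finite step [ACS, Ca]. Such a space $Y$ is a tower of principal bundles $Y_i\to Y_{i-1}$ with compact abelian structure groups.

A *grid* is a map $q:S_1\times\dots\times S_t\to Y$ whose restriction to every *box* $\prod_i[a_i,b_i]$ is a cube. Here $[a,b]$ is an ordered pair of distinct elements. Grids are restrictions of cubes, by embedding each $S_i$ as $\{0,e_1,e_2,\dots\}$.

For every prescribed value on a subgrid $A$, there is a Haar measure on the grids extending it: lift uniformly at each level of the tower. At level $i$ the lifts differ by sums of functions of at most $i$ coordinates. This gives two standard properties [Ca, §2.2].

**(H1)** The restriction to a subgrid $A'$ meeting $A$ is Haar given $A\cap A'$. If $A$ is a single point outside $A'$, the restriction is Haar.

**(H2)** For a grid with prescribed root, the restrictions to two unions of subgrids through the root are conditionally independent given their intersection.

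A Borel function $\rho$ on $t$-cubes is *additive* if $\rho[a,b]+\rho[b,c]=\rho[a,c]$ whenever three boxes of a grid agree in their other sides. It is a *cocycle* if it is also invariant under permutations of the coordinates. We cite three results, none of which involves a bound.

**(N1)** Borel morphisms between compact nilspaces are continuous [Ca, Theorem 2.4.6].

**(N2)** A continuous $\mathbb T$-valued polynomial of degree $\le s$ on a free nilspace is the reduction of a real polynomial of weighted degree $\le s$ [CGS2, §3].

**(N3)** The pullback of a $\mathbb T$-valued cocycle on $Y$, along a continuous morphism from a free nilspace, equals $dF$ for a Borel function $F$. Indeed, the cocycle comes from a Borel section of a compact extension [ACS, Lemma 3.16], and extensions of free nilspaces split [CGS2, Theorem 4.1].

All selections below can be made Borel, by the selection theorems for Borel sets whose sections are compact or have positive measure.

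### Four lemmas

**Lemma 1 (sampling).** For $f:G\to\mathbb D$ and uniform $h\in G^N$,
$$\mathbb E_{h,x}\big|\mathbb E_{v\in\{0,1\}^N}f(x+v\cdot h)-\mathbb Ef\big|^2\le2^{-N}.$$

*Proof.* The points $x+v\cdot h$ are uniform and pairwise independent. ∎

These $2^N$ samples cost only $\mathrm{poly}(N)$ dimensions.

**Lemma 2 (shifts).** Let $\pi:G\to X$ have degree $\le s$ and complexity $\le M$, and let $h\in G^N$ with $N\le\mathrm{poly}(M)$. There is a morphism $\pi^\sharp:G\to X^\sharp$ of degree $\le s$ and complexity $\mathrm{poly}(M)$, with the same vertical torus, such that each $\pi(x+v\cdot h)$ is a $B$-Lipschitz $Z$-equivariant function of $\pi^\sharp(x)$.

In particular, products of $O(1)$ such shifts of vertical characters, with total frequency zero, all factor through one morphism of degree $\le s-1$.

*Proof.* Let $H_i\le L^{\{0,1\}^N}$ be generated by the maps $v\mapsto g^{v^S}$, where $v^S=\prod_{j\in S}v_j$ and $g\in L_{i+|S|}$. Then $H_0$ is the Host–Kra group, $[H_i,H_j]\le H_{i+j}$, and $H_s$ is the diagonal copy of $L_s$.

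Let $X^\sharp$ be the quotient of $H_1$ by its $\Gamma$-valued elements. A Mal'cev basis consists of the monomials $v^S$ times the basis vectors of $L_{|S|+1}$. Hence $\dim X^\sharp\le M(N+1)^s$, and the heights are unchanged.

Put $\Pi(x)=(\pi(x+v\cdot h))_v$. The image under $\Pi$ of an $n$-cube is an $(N+n)$-cube of $X$. It therefore lifts to an element of $H_0$ times an $n$-cube of $H_1$. Since $H_0$ normalises every $H_i$, we get $\Pi=g_0\pi^\sharp$, where $g_0$ is a bounded lift of $\Pi(0)$ and $\pi^\sharp$ is a morphism. ∎

**Lemma 3 (covers).** Let $\pi:G\to L/\Gamma$ have degree $\le s$ and complexity $\le M$, with $s\ge1$. Give $\tilde G=\{(x,g):\pi(x)=g\Gamma\}$ the cubes of $G\times L$. Let $Q:\tilde G\to\mathbb T$ be any polynomial of degree $\le s$. Let $b:L\to[0,1]$ be $B$-Lipschitz and supported in a bounded ball that injects into $L/\Gamma$. Then
$$x\mapsto\sum_{g:(x,g)\in\tilde G}b(g)e(Q(x,g))$$
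is a nilsequence of degree $\le s$ and complexity $\mathrm{poly}(M)$.

*Proof.* For $z=(x,g)$ define $Q_z(\gamma)=Q(x,g\gamma)$ on $\Gamma$. If $(z_v)$ and $(\gamma_u)$ are cubes, then $Q_{z_v}(\gamma_u)$ has degree $\le s$ in $(v,u)$. So the coefficient of $v^S$ in $Q_{z_v}$ has degree $\le s-|S|$ on $\Gamma$. In particular, $Q_z-Q_{z'}$ always has degree $\le s-1$.

Lift one $Q_{z_0}$ to a real polynomial $R$ on $L$ with binomial coefficients in $[0,1)$. Put $Q'(x,g)=Q(x,g)-R(g)$. Then every $Q'_z$ has degree $\le s-1$.

Let $W_i$ be the real polynomials on $L$ of weighted degree $\le s-i$, with $L$ acting by $(gf)(y)=f(g^{-1}y)$. Filter $L'=L\ltimes W_1$ by the groups $L_i\ltimes W_i$. Let $\Gamma'$ be generated by $\Gamma$ and the polynomials in $W_1$ that are integral on $\Gamma$. The binomial basis shows that $L'/\Gamma'$ has complexity $\mathrm{poly}(M)$.

Set $\pi'(x)=gf_z\Gamma'$, where $f_z\in W_1$ lifts $Q'_z$. This is independent of the choices, since replacing $g$ by $g\gamma$ replaces $f_z$ by $\gamma^{-1}f_z\gamma$. Lifting the coefficients of the monomials $v^S$ shows that $\pi'$ is a morphism. The required function is $F\circ\pi'$, where
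$$F(gf\Gamma')=\sum_{\gamma\in\Gamma}b(g\gamma)\,e\big(f(\gamma)+R(g\gamma)\big).$$
This $F$ is well defined and $B$-Lipschitz. ∎

**Lemma 4 (local polynomials).** Let $\mathbb R^b$ be a free nilspace. Suppose a Borel map $F:[-1,1]^b\to\mathbb T$ has $\|dF\|\le\varepsilon$ on all $(s+1)$-cubes in its domain. Then there is a real polynomial $P$ of weighted degree $\le s$ with $\|F(x)-P(x)\|\le C\varepsilon$ whenever $\|x\|_\infty\le1/(4b)$. The constant does not depend on $b$.

*Proof.* We may assume $\varepsilon$ is small. Put $t=s+1$ and $a=1/(4t^2)$. Let $h_1,\dots,h_t\in\mathbb R^b$ have independent coordinates, each a sum of $t+1$ independent uniform variables on $[-a/2,a/2]$.

For $\|x\|_\infty\le1/2$, the variable $\xi_x=-\sum_{\omega\ne0}(-1)^{|\omega|}F(x+\omega\cdot h)$ lies within $\varepsilon$ of $F(x)$. It is continuous in $x$ in probability. So the phase $F_1(x)$ of $\mathbb E\,e(\xi_x)$ is continuous and within $\varepsilon$ of $F(x)$. Lift $F_1$ continuously to $\mathbb R$. The cubes in a box form a convex set containing the constant cubes, so $|dF_1|\le C\varepsilon$ in $\mathbb R$.

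For $\|x\|_\infty\le1/4$ put $F_2(x)=-\sum_{\omega\ne0}(-1)^{|\omega|}\mathbb EF_1(x+\omega\cdot h)$. Then $|F_2-F_1|\le C\varepsilon$. A derivative of $F_2$ of order $l\le t$ is an $O(1)$ combination of averages of the corresponding differences of $F_1$, with step $a$.

Suppose its directions $e_{i_1},\dots,e_{i_l}$ have total weight at least $t$. Partition $[t]$ into nonempty sets $S_j$, with $|S_j|$ at most the weight of $e_{i_j}$. The difference is then $\pm dF_1$ on the cube $v\mapsto x+a\sum_jv^{S_j}e_{i_j}$, so the derivative is $O(\varepsilon)$. Take $P$ to be the Taylor terms of $F_2$ at $0$ of weight $\le s$. The error is at most $C\varepsilon\sum_{l\le t}(b\|x\|_\infty)^l$. ∎

## 3. Dimension-free stability of cocycles

Let $Y$ be a compact nilspace and $2\le t\le k+1$, and let $\varepsilon$ be sufficiently small. A *tricube* over a $t$-cube $c$ is a grid $\Theta$ on $\{0,1,2\}^t$ extending $c$. Let $\Theta_\omega$ be its restriction to $\prod_i[\omega_i,2]$. If $\Theta$ is Haar given $c$, then $\Theta_\omega$ is Haar with root $c_\omega$. Put
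$$\rho^\Sigma(\Theta)=\sum_\omega(-1)^{|\omega|}\rho(\Theta_\omega).$$
For additive $\rho$ this equals $\rho(c)$. Write $\mathbb E^y$ for Haar expectation given the root $y$.

**Lemma 5.** If $\alpha$ is an additive $\mathbb T$-valued function on $t$-cubes with $\mathbb E\|\alpha\|\le\varepsilon$, then $\alpha=du$ for a Borel $u$ with $\mathbb E\|u\|\le C\varepsilon$.

*Proof.* Two independent cubes rooted at $y$ occur as the boxes $[0,1]^t$ and $[0,2]^t$ of a Haar grid rooted at $y$. Changing one side at a time changes $\alpha$ by its values on boxes avoiding the root, and these boxes are Haar. So for every $y$ there is $u_0(y)$ with $\mathbb E^y\|\alpha-u_0(y)\|\le t\varepsilon$. Also $\mathbb E\|u_0\|\le C\varepsilon$.

Tricubes now give $\|\alpha-du_0\|\le C\varepsilon$ on every cube. The small real lift $\alpha_1$ of this difference is additive. Averaging over tricubes gives $\alpha_1=du_1$, where $u_1(y)=\mathbb E^y\alpha_1$. ∎

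**Lemma 6.** Let $\rho$ be a Borel $\mathbb T$-valued function on $t$-cubes. Let $\varepsilon(y)$ be the sum, over the $t$ directions, of $\mathbb E^y\|\rho[0,1]+\rho[1,2]-\rho[0,2]\|$. Suppose $\mathbb E_y\varepsilon(y)\le\varepsilon$, and that permuting coordinates changes $\rho$ by at most $\varepsilon$ in mean. Then there is a cocycle $\rho^*$ with
$$\mathbb E^y\|\rho^*-\rho\|\le C(\varepsilon+\varepsilon(y))\qquad\text{for every }y.$$

*Proof.* Write $\approx$ for equality up to mean error $O(\varepsilon)$.

**Step 1: repair each root.** Fix $y$, and take a Haar grid $q$ on $\{0,1,2,3\}^t$ rooted at $y$. To a box associate the chain $\bigotimes_i(\delta_{a_i}-\delta_{b_i})$. Call the box *free* if it avoids the origin.

Every fixed linear relation between chains of free boxes holds for $\rho$ up to $\approx$. To see this, take a free box and expand a side avoiding $0$ in the edges $[1,a]$ with $a\ge2$. Then expand its other sides in the edges $[1,a]$ with $a\ne1$. Only additivity on subgrids avoiding the origin is used, and these are Haar. (Reversing a side follows from two such relations.) The resulting chains are linearly independent, which proves the claim.

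For $I=\prod[0,a_i]$ and $I'=\prod[0,b_i]$ with all $a_i\ne b_i$, put
$$D(I,I')=\sum_i\rho\Big(q\,\Big|\prod_{l<i}[0,b_l]\times[a_i,b_i]\times\prod_{l>i}[0,a_l]\Big).$$
The chain of this sum is $I'-I$. With $I_j=[0,j]^t$ we therefore have
$$D(I_1,I_2)\approx D(I_3,I_2)-D(I_3,I_1).$$
By (H2), the two sides are conditionally independent given $q|I_1$ and $q|I_2$. Hence $D(I_1,I_2)\approx\theta(q|I_1,q|I_2)$ for a Borel function $\theta$. By relabelling, the same holds for every pair $I,I'$ as above.

The cube $q|I_3$ is independent of $q|\{0,1,2\}^t$. Fix a suitable value $c_0$ of it and put $\rho_y=\theta(c_0,\cdot)$. In each direction we obtain
$$\rho_y[0,2]-\rho_y[0,1]\approx\rho[1,2].\tag{1}$$
Changing one side thus changes $\rho_y-\rho$ by $O(\varepsilon+\varepsilon(y))$ in mean. After adding a constant to $\rho_y$, we have $\mathbb E^y\|\rho_y-\rho\|\le C(\varepsilon+\varepsilon(y))$. Define $\rho_0(c)=\rho_{c(0)}(c)$.

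**Step 2: make the error uniform.** Fix any cube $c$ and extend it to a Haar grid on $\{0,1,2,3\}^t$. For $b\in\{2,3\}^t$, consider the sum $\sum_\omega(-1)^{|\omega|}\rho_0(\prod_i[\omega_i,b_i])$. By (1), changing $b_i$ changes each term by approximately a quantity independent of $\omega_i$. These changes cancel.

The choices $b=(2,\dots,2)$ and $b=(3,\dots,3)$ give independent tricubes over $c$. So for every $c$ there is a value $\rho_1(c)$ with $\rho_0^\Sigma(\Theta)\approx\rho_1(c)$.

Given any $3\times2\times\dots\times2$ grid, extend it randomly by one new symbol in each direction. This produces Haar tricubes over its three cubes. Across these, the $\Sigma$-sum of any function is exactly additive. Hence $\rho_1$ is additive up to $O(\varepsilon)$ everywhere.

**Step 3: average.** Let $\{\cdot\}$ denote the small real lift, and put
$$\rho_2(c)=\rho_1(c)+\mathbb E_\Theta\{\rho_1^\Sigma(\Theta)-\rho_1(c)\}.$$
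The same three tricubes show that $\rho_2$ is exactly additive.

Let $c$ be Haar with root $y$. For $\omega\ne0$ the cube $\Theta_\omega$ is Haar, so $\rho_0(\Theta_\omega)\approx\rho(\Theta_\omega)$. Now (1) and the relations between free boxes give $\rho_2(c)\approx\rho_0^\Sigma(\Theta)\approx\rho_y(c)$.

**Step 4: symmetrise.** On a $(t+1)$-cube, take the difference of $\rho_2$ on the two faces normal to the last coordinate. This difference is unchanged when the last coordinate is exchanged with another one, because $[00,10]-[01,11]=[00,01]-[10,11]$. So it is fully symmetric.

Consequently, for a permutation $\gamma$, the additive function $\alpha=\rho_2\circ\gamma-\rho_2$ agrees on opposite faces of every $(t+1)$-cube. It also has mean norm $O(\varepsilon)$. A Haar cube with any prescribed root is opposite to an unconditioned Haar cube, so $\mathbb E^y\|\alpha\|=O(\varepsilon)$ for every $y$. By tricubes, $\alpha$ is uniformly $O(\varepsilon)$. Take $\rho^*=\rho_2+\mathbb E_\gamma\{\rho_2\circ\gamma-\rho_2\}$. ∎

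## 4. Models and integration

In this section and the next, $\pi:G\to X$ has degree $\le s$ and complexity $\le M$, and $\eta=e^{-M}$. Let $W$ denote the Wasserstein distance, that is, the least mean distance in a coupling. The cube dimensions $a,n$ are at most $2k+4$.

**Proposition $\mathbf M_s$ (model).** There is a nilmanifold $X^+=L^+/\Gamma^+$ of degree $\le s$ and complexity $\mathrm{poly}(M)$, having $X$ as a direct factor with projection $\iota$. There is a closed set $Y\subset X^+$ that is an $s$-step nilspace with the cubes of $X^+$, and a morphism $\varphi:G\to Y$ with $\iota\varphi=\pi$. They satisfy the following.

**(a)** For an $a$-cube $c$ of $G$ and $n\ge a$, let $q$ be a uniform $n$-cube with face $c$. Let $q'$ be a Haar $n$-cube of $Y$ with face $\varphi c$. Then $\mathbb E_cW(\pi q,\iota q')\le\eta$.

**(b)** Let $\tilde Y\subset L^+$ be the preimage of $Y$. Each $z\in\tilde Y$ is the origin of a coordinate system identifying $\tilde Y$ with a free nilspace. Let $U_z$ be the set where the integer coordinates vanish and the real coordinates lie in $[-1,1]$. Then $\eta U_z$ contains the ball of radius $r=\exp(-\mathrm{poly}(M))$ about $z$ in $\tilde Y$.

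**(c)** Let $c$ be the image in $Y$ of an $a$-cube in $U_z$. There is a random cube $q:\{0,1\}^a\times\{0,1\}^n\to Y$ with $q(\cdot,0)=c$ and $\mathbb E\operatorname{diam}\iota q(\cdot,u)\le\eta$ for each $u$. For every affine map $\theta:\{0,1\}^n\to\{0,1\}^a$, the cube $u\mapsto q(\theta(u),u)$ is Haar given its root.

Part (a) also applies to grids. By passing to a face that avoids the root, it applies to unconditioned cubes too. We do not claim that $\varphi$ is equidistributed in $Y$: only the statistics seen through $\iota$ agree. This is why no iteration is needed.

**Proposition $\mathbf E_s$ (integration).** Let $s\ge1$, $\chi:G\to\mathbb T$ and $\varepsilon\ge e^{-M}$. Suppose a $\mathbb D$-valued $e^M$-Lipschitz function $R$ satisfies
$$\mathbb E_c|e(d\chi(c))-R(\pi c)|\le\varepsilon$$
over $(s+1)$-cubes. Then there are boundedly many nilsequences $\psi_j$ of degree $\le s$ and complexity $\mathrm{poly}(M)$ with
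$$\sum_j|\psi_j|=1,\qquad\sum_j\mathbb E\big|\psi_j-|\psi_j|e(\chi)\big|\le C\varepsilon.$$

A *witness* for $\lambda\in\widehat Z$ consists of a morphism $\pi':G\to X'$ of degree $\le s-1$ and a Lipschitz function $w:X\times X'\to\mathbb D$ of vertical frequency $\lambda$. Its *error* is $\mathbb E_x|1-w(\pi x,\pi'x)|$. Its complexity is that of this nilsequence.

**Proposition $\mathbf R_s$ (degree lowering).** Let $s\ge1$ and $f(x)=\prod_j\Phi_j(\pi(x+a_j))$. Here there are $O(1)$ vertical characters $\Phi_j:X\to\mathbb D$, with frequencies and Lipschitz norms at most $e^M$. If $\|f\|_{U^s}\ge e^{-M}$, then their total frequency $\lambda$ has a witness of error $\le e^{-M}$ and complexity $\mathrm{poly}(M)$.

The statement $\mathbf M_0$ is trivial. We prove $\mathbf R_1$ and the implications
$$\mathbf M_s\Rightarrow\mathbf E_s,\qquad\mathbf E_{s-1}\Rightarrow\mathbf R_s,\qquad\mathbf M_{s-1}\wedge\mathbf R_s\Rightarrow\mathbf M_s.$$

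### Proof that $\mathbf M_s$ implies $\mathbf E_s$

We may assume $\varepsilon$ is small. Take a model with parameter $2M$, and let $\rho$ be the phase of $R\circ\iota$. Put
$$\kappa(y)=\sum_{\text{directions}}\mathbb E^y\big|1-R[0,1]\,R[1,2]\,\overline{R[0,2]}\big|,$$
where $R$ is evaluated through $\iota$. Up to a constant, $\kappa(y)$ dominates both $\mathbb E^y(1-|R|)$ and the quantity $\varepsilon(y)$ of Lemma 6.

Since $d\chi$ is a cocycle, (a) gives $\mathbb E_y\kappa(y)\le C\varepsilon$ and $\mathbb E_x\kappa(\varphi x)\le C\varepsilon$. It also shows that $\rho$ is symmetric up to mean error $C\varepsilon$. Lemma 6 gives a cocycle $\rho^*$ with
$$\mathbb E^y|e(\rho^*)-R\circ\iota|\le C(\varepsilon+\kappa(y))\qquad\text{for every }y.\tag{2}$$

Let $c$ be a uniform cube of $G$ and $\Theta$ a Haar tricube over $\varphi c$. In mean, the product $\prod_\omega\mathcal C^{|\omega|}R(\iota\Theta_\omega)$ is within $C\varepsilon$ of $e(\rho^*(\varphi c))$ by (2). It is within $C\varepsilon$ of $e(d\chi(c))$ by (a). Apply Lemma 5 on $G$ to $d\chi-\rho^*\circ\varphi$. This gives $\chi^*$ with
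$$d\chi^*=\rho^*\circ\varphi,\qquad\mathbb E\|\chi^*-\chi\|\le C\varepsilon.$$
By (N3), $\rho^*$ pulls back to $dF$ on $\tilde Y$. Therefore $Q(x,z)=\chi^*(x)-F(z)$ is an exact polynomial of degree $\le s$ on the cover of $G$ defined by $\varphi:G\to X^+$.

It remains to control $F$ locally. Regard $\kappa$ also as a function on $\tilde Y$. By (c) with $a=1$, it varies by at most $C\varepsilon$ on each $U_z$.

Apply (c), with $a=n=s+1$, to a cube $c$ in $U_z$. Sending $0,1,2$ to $(0,0),(1,0),(0,1)$ in each direction turns $q$ into a tricube over $c$. Its subcubes are
$$\Theta_\omega(u)=q\big((\omega_i(1-u_i))_i,\,u\big).$$
Each is Haar given its root, and their images under $\iota$ are close to one another. So (2) gives $\|dF(c)\|\le C(\varepsilon+\kappa(z))$.

Since $M$ is large, $e^{-2M}\le1/(4\dim X^+)$. Lemma 4 and (b) therefore give a polynomial $P_z$ of degree $\le s$, defined on all of $\tilde Y$, with $\|F-P_z\|\le C(\varepsilon+\kappa(z))$ on the $r$-ball about $z$.

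Decrease $r$ below the injectivity radius. Take a Lipschitz partition of unity $(b_j)$ on $\varphi(G)$, of bounded size, supported on $r$-balls centred in $\varphi(G)$. Let $z_j$ be bounded lifts of the centres. Lemma 3, applied to $Q+P_{z_j}$ and the lift of $b_j$, gives a nilsequence $\psi_j$ with $|\psi_j|=b_j\circ\varphi$. On its support, the phase of $\psi_j(x)$ is within $C(\varepsilon+\kappa(\varphi x))$ of $\chi^*(x)$. Summing over $j$ and averaging over $x$ finishes the proof. ∎

### Proof of $\mathbf R_s$

We first find a function $f_1$ with $|\mathbb Ef_1|\ge1/B$ that is a product of shifted vertical characters of total frequency $\lambda$ and a nilsequence of degree $\le s-1$. If $s=1$, take $f_1=f$.

Let $s\ge2$, and let $\varepsilon$ be a small constant. Take a Gaussian combination of the $\Psi_{\lambda,j}$, multiply it by a large constant, and project onto $\mathbb D$. This gives a $B$-Lipschitz $\Psi$ of frequency $\lambda$ with $|\Psi\circ\pi|=1$ outside a set of density $\varepsilon$. Let $\chi$ be the phase of $\Psi\circ\pi$, and put $\beta=\|f\|_{U^s}^{2^s}$.

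Apply Lemma 1 in the group of $s$-cubes. It gives cubes $c^1,\dots,c^N$ with $N=O(M)$ such that $e(d\chi(c))$ is within $C\varepsilon$, in mean, of
$$\beta^{-1}\,\mathbb E_v\prod_\omega\mathcal C^{|\omega|}\Big[\Psi(\pi c_\omega)\,\overline{f\big(c_\omega+\textstyle\sum_iv_ic^i_\omega\big)}\Big].$$
By Lemma 2, all the brackets factor through one morphism of degree $\le s-1$ and complexity $\mathrm{poly}(M)$. So $\mathbf E_{s-1}$ applies, and $f_1=(\Psi\circ\pi)\bar\psi_j$ works for some $j$.

By Lemma 1 again, there is $h\in G^N$ with $N=\mathrm{poly}(M)$ such that
$$w_0(x)=(\mathbb Ef_1)^{-1}\,\mathbb E_vf_1(x+v\cdot h)$$
satisfies $\mathbb E|1-w_0|\le e^{-M}$. Write $w_0(x)=\sum_j\Psi_{\lambda,j}(\pi x)\big[\overline{\Psi_{\lambda,j}(\pi x)}\,w_0(x)\big]$. By Lemma 2, these brackets factor through one morphism of degree $\le s-1$. Projecting onto $\mathbb D$ gives the witness. ∎

## 5. Construction of the model

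Assume $\mathbf M_{s-1}$ and $\mathbf R_s$. Choose $M\ll M_1\ll M_2\ll M_3\ll M_4$, each a sufficiently large fixed power of the previous one. Write $B_j$ for quantities at most $\exp(\mathrm{poly}(M_j))$, and $\tau$ for quantities at most $B_1e^{-M_2}$. In particular $B_3e^{-M_4}\le\tau$.

### Step 1: resonant frequencies

By (G1) and (G2), fix a family $\mathcal F$ of $\mathbb D$-valued vertical characters with the following property. Up to an additive constant, every 1-Lipschitz function of $O(1)$ variables in $X$ is within $\eta/8$ of a linear combination of products $\prod_v\Phi_v(x_v)$ with $\Phi_v\in\mathcal F$. The size of $\mathcal F$, its frequencies and Lipschitz norms, and the coefficients are all at most $e^{M_1}$.

Call $\lambda$ *resonant* if $|\lambda|\le e^{2M_1}$ and it has a witness of error $\le e^{-M_2}$ and complexity $\le M_3$. Let $\Lambda$ be the group generated by the resonant frequencies, and let $K=\Lambda^\perp\le Z$.

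A maximal independent set of resonant frequencies spans a subgroup of index at most $B_1$ in $\Lambda$. Each further generator at least halves this index, so $\mathrm{poly}(M_1)$ resonant frequencies generate $\Lambda$. Hermite normal form gives a basis $\lambda_1,\dots,\lambda_m$ consisting of combinations of these with coefficients at most $B_1$. This basis identifies $Z/K$ with $\mathbb T^m$.

Multiplying witnesses and their conjugates gives witnesses $w_i$ for the $\lambda_i$. They have error $\tau$, complexity $\mathrm{poly}(M_3)$, and a common morphism $\pi':G\to X'$. Apply $\mathbf M_{s-1}$, with parameter $M_4$, to $(\bar\pi,\pi'):G\to\bar X\times X'$. Call the resulting objects $Y^-,\varphi^-,\iota^-$.

### Step 2: an exact section

Write $\iota^-y=(\bar y,y')$. For $x\in X/K$ above $\bar y$, put $w_i(x,y)=w_i(x,y')$. Choose a Borel map $\sigma_0:Y^-\to X/K$, with $\sigma_0y$ above $\bar y$, such that $w_i(\sigma_0y,y)\ge0$ for all $i$.

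For an $(s+1)$-cube $q$ of $Y^-$, choose a cube $\hat q$ of $X/K$ above $\bar q$, and put
$$\alpha(q)=\sum_v(-1)^{|v|}(\sigma_0q_v-\hat q_v)\in\mathbb T^m,\qquad W_i(q)=\prod_v\mathcal C^{|v|}w_i(\hat q_v,q_v).$$
Neither depends on $\hat q$. The function $\alpha$ is additive, and $W_i\,e(\alpha_i)=\prod_vw_i(\sigma_0q_v,q_v)\ge0$.

By (G3), $W_i$ is a $B_3$-Lipschitz function of $\iota^-q$. On images of cubes of $G$, it is within $\tau$ of $1$ in mean. So (a) for $Y^-$ gives
$$\mathbb E|1-W_i|\le\tau,\qquad\mathbb E_x\mathbb E^{\varphi^-x}|1-W_i|\le\tau.\tag{3}$$
Thus $\mathbb E\|\alpha_i\|\le\tau$. Lemma 5 gives $\alpha_i=du_i$ with $\mathbb E\|u_i\|\le\tau$. Then $\sigma=\sigma_0-u$ is a morphism $Y^-\to X/K$, and it is continuous by (N1).

Put $\operatorname{err}(y)=\sum_i|1-w_i(\sigma y,y)|$. We have
$$\mathbb E_y\operatorname{err}(y)\le\tau,\qquad\mathbb E_x\operatorname{err}(\varphi^-x)\le\tau.\tag{4}$$
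The first bound follows from the first part of (3) and the bound on $u$. For the second, take $\hat q=\sigma q$ in the second part of (3), and note that the vertices other than the root are Haar.

The difference between $\pi\bmod K$ and $\sigma\varphi^-$ is a polynomial $G\to\mathbb T^m$. By (4) its coordinates have mean norm at most $\tau$. Each value is an alternating sum over the other vertices of a random cube, so the coordinates are uniformly at most $\tau$. Their small lifts are real polynomials on a finite group, and are therefore constant. Add this constant to $\sigma$. Now $\sigma\varphi^-=\pi\bmod K$, and (4) still holds.

Finally,
$$\operatorname{dist}(\sigma y_1,\sigma y_2)\le B_3\operatorname{dist}(\iota^-y_1,\iota^-y_2)+B_1\big(\operatorname{err}(y_1)+\operatorname{err}(y_2)\big).\tag{5}$$
To see this, move $\sigma y_1$ to a nearest point of the fibre containing $\sigma y_2$. The remaining vertical displacement is measured by the phases of the $w_i$.

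### Step 3: the space $Y$ and property (a)

Define
$$Y=\{(x,y)\in X\times Y^-:\ x\bmod K=\sigma y\},\qquad\varphi=(\pi,\varphi^-).$$
This is a degree-$s$ extension of $Y^-$ by $K$, so it is an $s$-step nilspace. Let $X^+$ be the product of $X$ with the nilmanifold containing $Y^-$.

Let $V$ be the group of $K$-valued polynomials of degree $\le s$ on $\{0,1\}^n$ that vanish on the given face. It is generated by the maps $v\mapsto v^Sz$ with $z\in K$, $|S|\le s$ and $S\not\subset[a]$. We claim that adding a uniform element of $V$ changes the law of $\pi q$ by at most $\eta/2$, on average over $c$.

By Kantorovich duality, it suffices to test products $\prod_v\Phi_v(\pi q_v)$ from $\mathcal F$, with frequencies $\lambda_v$. Products invariant under $V$ are unaffected. Any other product has $V$-average zero, and there is an $S$ as above with $\mu=\sum_vv^S\lambda_v\notin\Lambda$.

Write $q_v=x+v\cdot h$ and test this product against a function $b(c)$ with $|b|\le1$. Fix $x$ and all $h_i$ with $i\notin S$. The function $b$, and every factor with $v^S=0$, omits some variable $h_i$ with $i\in S$. Cauchy–Schwarz therefore bounds the remaining average by the $U^{|S|}$ norm of
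$$y\mapsto\prod_{v:\,v^S=1}\Phi_v\Big(\pi\big(y+\textstyle\sum_{i\notin S}v_ih_i\big)\Big).$$
This norm is at most $e^{-M_2}$, since otherwise $\mathbf R_s$ would make $\mu$ resonant. The claim follows.

Next, use (a) for $Y^-$ to couple $q$ with a Haar cube $q^-$ having face $\varphi^-c$. Vertices outside the face are uniform in $G$ and Haar in $Y^-$ respectively. By (4) and (5), the cubes $\pi q\bmod K$ and $\sigma q^-$ are within $\tau$ in mean.

By (G3), they have lifts with face $\pi c$ that are within $\tau$ in mean; any small discrepancy on the face is a $K$-valued polynomial and can be subtracted. Add the same uniform element of $V$ to both lifts. The second then has the law of $\iota q'$. This proves (a).

### Step 4: property (b)

Fix $(g_0,z_0)\in\tilde Y$, and let $U^-$ be the box at $z_0$ in $\tilde Y^-$. Regard $\sigma$ also as a map on $\tilde Y^-$.

Apply (c) for $Y^-$ to two points of $U^-$, with $n=s+1$. By (4) and (5), corresponding non-root vertices have $\sigma$-images within $\tau$ in mean. Corner completion in $X/K$ then gives $\operatorname{diam}\sigma(U^-)\le\tau$.

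Write $X/K=L/H$, where $H=\Gamma\tilde K$ and $\tilde K\le L_s$ is the preimage of $K$. In Mal'cev coordinates $H$ is a free nilspace. Its identity component $\tilde K^0$ is a central vector group.

Lift $\sigma$ to a continuous morphism $\tilde\sigma:\tilde Y^-\to L$, one level at a time. If a lift is correct modulo $L_i$, its error modulo $L_{i+1}$ is a torus-valued polynomial of degree $\le i$, which lifts by (N2). Multiply by a constant in $H$ so that $\tilde\sigma(z_0)=g_0$. Then multiply by a $\tilde K^0$-valued polynomial so that the top Mal'cev coordinates of $\tilde\sigma g_0^{-1}$ are orthogonal to $\tilde K^0$. Since $U^-$ is connected and $\sigma(U^-)$ is small, $\tilde\sigma(U^-)$ now lies within $\tau$ of $g_0$.

The map $(h,z)\mapsto(\tilde\sigma(z)h,z)$ is a nilspace isomorphism $H\times\tilde Y^-\to\tilde Y$. For coordinates on $\tilde K^0$, use an orthogonal basis of vectors of length $\xi=e^{-M_2/2}$.

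Take $r\le e^{-M_2}$ no larger than the radius supplied for $Y^-$. If $(g,z)\in\tilde Y$ is within $r$ of $(g_0,z_0)$, then $z\in\eta U^-$ and $g$ is within $\tau$ of $\tilde\sigma(z)$. The injectivity radius of $X/K$ forces $h=\tilde\sigma(z)^{-1}g$ to lie in $\tilde K^0$, with length at most $\tau\le\eta\xi$. This proves (b).

### Step 5: property (c)

Let $c=(c^X,c^-)$ come from the box just defined, so that $\operatorname{diam}c^X\le B_1\xi$. Let $q^-$ be given by (c) for $c^-$, and put $\bar q=\sigma q^-$. Then $\mathbb E\operatorname{diam}\bar q(\cdot,u)\le\tau$. For $u\ne0$ this follows from (4) and (5), and for $u=0$ from Step 4.

Lift the cube $(\omega,u)\mapsto\bar q(0,u)$ to a cube of $X$ that is independent of $\omega$ and has root $c^X(0)$. Use (G3) to choose a nearby lift of $\bar q$. On $u=0$, this lift differs from $c^X$ by a $K$-valued polynomial in $\omega$. Subtract that polynomial for every $u$. The slices now have mean diameter at most $B_1\xi\le\eta$.

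Finally, add a uniform $K$-valued polynomial in $u$ of degree $\le s$ that vanishes at $0$. This leaves the diameters unchanged. It makes each cube $u\mapsto q(\theta(u),u)$ a uniform lift, with prescribed root, of a Haar rooted cube of $Y^-$. This proves (c), and hence $\mathbf M_s$. ∎

## 6. Higher-order characters with polynomial bounds

Write $T^hf(x)=f(x+h)$. Let $\mathcal U_0$ be the constants in $\mathbb D$. Let $\mathcal U_j$ be the closed convex hull of the functions
$$x\mapsto\mathbb E_af(x+a)b_a(x),\qquad|f|\le1,\quad b_a\in\mathcal U_{j-1}.$$
By induction, $\mathcal U_j$ is closed under shifts, conjugation and products. For products, fix the difference of the two averaging variables.

Induction and the Gowers–Cauchy–Schwarz inequality give $|\langle f,u\rangle|\le\|f\|_{U^{j+1}}$ for $u\in\mathcal U_j$. If $|f|\le1$, its usual dual function $u$ lies in $\mathcal U_j$ and satisfies $\langle f,u\rangle=\|f\|_{U^{j+1}}^{2^{j+1}}$.

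Call $g:G\to\mathbb D$ a *$j$-character* if $\bar g\,T^hg\in\mathcal U_{j-1}$ for every $h$.

**Proposition 7.** Let $j\ge1$ and $\delta\le1/2$. If $|f|\le1$ and $\|f\|_{U^{j+1}}\ge\delta$, then $|\langle f,g\rangle|\ge\delta^C$ for some $j$-character $g$.

*Proof.* The case $j=1$ is Fourier analysis. Assume the result for $j$, and let $\|f\|_{U^{j+2}}\ge\delta$. For all $a$ in a set $A$ of density at least $\delta^C$, there are $j$-characters $g_a$ with $\langle\bar f\,T^af,g_a\rangle\ge\delta^C$. In particular $\|g_a\|_2\ge\delta^C$.

A *word* is a list of $O(1)$ letters $a$ or $\bar a$, with $a\in A$. Given shifts $y=(y_i)$, let $\Pi_y$ be the product of the corresponding functions $T^{y_i}g_a$ or $T^{y_i}\bar g_a$. Call the word *null* if $\Pi_y\in\delta^{-C}\mathcal U_{j-1}$ for every $y$. The constant $C$ will increase $O(1)$ times. There are three rules.

- Concatenations and conjugates of null words are null.
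- A pair $a\bar a$ can be cancelled from a null word. Give both letters the same shift and average over it.
- If $|\mathbb E\Pi_y|\ge\delta^C$ for one $y$, the word is null. Indeed, $\Pi_{y'}\overline{\mathbb E\Pi_y}=\mathbb E_h\Pi_{y'}T^h\bar\Pi_y\in\mathcal U_{j-1}$.

We have $\mathbb E_{x,y}f(y)\bar f(x)1_A(y-x)\bar g_{y-x}(x)\ge\delta^C$. Apply Cauchy–Schwarz twice and use the third rule. This gives at least $\delta^C|G|^3$ quadruples in $A$ with $a-b=c-d$ and $a\bar b\bar cd$ null. In this case say that $(a,b)$ is *related* to $(c,d)$. The pairs related to at least $\delta^C|G|$ others form a bipartite graph of density at least $\delta^C$.

By the graph lemma underlying the Balog–Szemerédi–Gowers theorem [Go], there is $A'\subset A$ of density at least $\delta^C$ in which any $a,a'$ are joined by at least $\delta^C|G|^3$ walks of length four.

Replace the four edges of such a walk by related pairs $(c_i,d_i)$. Given $a$, the resulting 8-tuple determines the walk. We obtain at least $\delta^C|G|^7$ of the $|G|^7$ solutions of
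$$\sum_{i=1}^4(-1)^{i+1}(c_i-d_i)=a-a'.$$
If $(a,a')$ and $(b,b')$ share a tuple, the first two rules show that $a\bar a'\bar bb'$ is null.

For each $u$, take a maximal family of pairs in $A'$ with difference $u$ and disjoint sets of tuples. It follows that the pairs with difference $u$ split into at most $\delta^{-C}$ classes. Each class has a representative $(b,b')$ such that $a\bar a'\bar bb'$ is null throughout the class.

Put $g(x)=\mathbb E_a1_{A'}(a)f(x+a)\bar g_a(x)$, so that $\langle g,f\rangle\ge\delta^C$. With $F_u=\bar f\,T^{h+u}f$, we have
$$g(x+h)\bar g(x)=\mathbb E_u\mathbb E_{a'}1_{A'}(a')1_{A'}(a'+u)\,F_u(x+a')\,\bar g_{a'+u}(x+h)\,g_{a'}(x).$$
Split the inner average into classes. For the class of $(b,b')$, put $\gamma=T^z\bar g_b\cdot T^{z'}g_{b'}$ and insert
$$1=\|g_b\|_2^{-2}\|g_{b'}\|_2^{-2}\,\mathbb E_{z,z'}|\gamma(x+a')|^2.$$
Each term becomes $(F_u\gamma)(x+a')$ times a product associated with a null word. Hence $\bar g\,T^hg\in\delta^{-C}\mathcal U_j$, and $\delta^Cg$ is a $(j+1)$-character. ∎

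## 7. Proof of Theorem A

We prove the following statement by induction on $k$. The case $k=0$ is trivial.

**($\mathbf T_k$)** For $\varepsilon\le1/2$, every $u\in\mathcal U_k$ is within $\varepsilon$ in $L^1$ of a $\mathbb D$-valued nilsequence of degree $\le k$ and complexity $\varepsilon^{-C}$.

**Reduction to characters.** Suppose $u$ is not within $\varepsilon$ of $D$ times the convex hull of the $k$-characters. By Hahn–Banach there is $f:G\to\mathbb D$ with
$$1\ge\operatorname{Re}\langle f,u\rangle\ge\varepsilon+D\sup_g|\langle f,g\rangle|.$$
Then $\|f\|_{U^{k+1}}\ge\varepsilon$, which contradicts Proposition 7 for a suitable $D=\varepsilon^{-C}$. Random sampling reduces the convex combination to $\varepsilon^{-C}$ terms. So it suffices to approximate one $k$-character $g$ to within $O(\varepsilon)$. We may assume $\|g\|_1\ge\varepsilon$.

Call a function *tame* if, for every $\theta\le1/2$, it is within $\theta$ in $L^1$ of a nilsequence of degree $\le k-1$ and complexity $(\varepsilon\theta)^{-C}$. By $\mathbf T_{k-1}$, all the functions $T^ag\,T^b\bar g$ are tame.

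**A phase for $g$.** Choose independent uniform $y_i\in G$ and $t_i\in[0,1]$. Let $i(x)$ be the first index with $|g(x+y_i)|>t_i$, and let $\chi(x)$ be the phase of $g(x+y_{i(x)})$.

Let $E_n$ be the set of $x$ such that either $i(x)>n$, or $|g(x+y_i)|$ is within $n^{-3}$ of $t_i$ for some $i\le n$. Its expected density is at most $(1-\varepsilon)^n+2n^{-2}$. Fix a choice of the $y_i,t_i$ with $\sum_nn^{1/2}\,\mathbb P(E_n)\le C\varepsilon^{-2}$.

Outside $E_n$, the function $f_h=e(\chi)T^h\bar g$ is a $\mathrm{poly}(n)$-Lipschitz function of the tame functions $T^{y_i}g\,T^h\bar g$ and $|T^{y_i}g|^2$, for $i\le n$. So every $f_h$ is tame. Sampling $z$ in the identity
$$e(T^h\chi-\chi)=\|g\|_2^{-2}\,\mathbb E_z(T^hf_{z-h})\bar f_z$$
shows that every derivative $e(T^h\chi-\chi)$ is tame too.

**Integration.** We have $\|g\|_2^2\,g=\mathbb E_aT^ag\,(g\,T^a\bar g)\in\mathcal U_k$. Pairing with $g$ gives $\beta:=\|g\|_{U^{k+1}}^{2^{k+1}}\ge\varepsilon^C$. For every $(k+1)$-cube $c$,
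$$e(d\chi(c))=\beta^{-1}\,\mathbb E_{c'}\prod_\omega\mathcal C^{|\omega|}f_{c'_\omega}(c_\omega).$$
Sample $\varepsilon^{-C}$ cubes $c'$ and approximate the tame factors. This verifies the hypothesis of $\mathbf E_k$ with $M=\varepsilon^{-C}$. Let $\psi_1,\dots,\psi_J$ be the resulting nilsequences, where $\log J\le\varepsilon^{-C}$, and put $m_j=\mathbb E|\psi_j|$.

**From one piece to the whole group.** By Lemma 1, choose $h\in G^N$ with $N=O(\log(J/\varepsilon))$ such that, for all $j$,
$$\mathbb E_x\Big|\mathbb E_v|\psi_j|(x-v\cdot h)-m_j\Big|\le\varepsilon^2/J.$$
Approximate each $e(T^{h_i}\chi-\chi)$ within $\varepsilon/N$ by a $\mathbb D$-valued nilsequence $\phi_i$ of complexity $\varepsilon^{-C}$. By telescoping,
$$\Phi_v(y)=\prod_{i:\,v_i=1}\phi_i\Big(y+\sum_{l<i}v_lh_l\Big)$$
is within $\varepsilon$ of $e(\chi(y+v\cdot h)-\chi(y))$ in $L^1$. Hence
$$\sum_j\mathbb E_{v,y}\Big|\psi_j(y)\Phi_v(y)-|\psi_j(y)|\,e(\chi(y+v\cdot h))\Big|\le C\varepsilon.$$
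Since $\sum_jm_j=1$, some $j$ has $m_j\ge\varepsilon/J$ and contributes at most $C\varepsilon m_j$. For this $j$, the function
$$x\mapsto m_j^{-1}\,\mathbb E_v(\psi_j\Phi_v)(x-v\cdot h)$$
is within $C\varepsilon$ of $e(\chi)$ in $L^1$.

This function involves only $\psi_j$ and the $\phi_i$, evaluated at points $x-v'\cdot h$ with $v'\in\{0,1\}^N$. By Lemma 2 it is a nilsequence of degree $\le k$ and complexity $\varepsilon^{-C}$. Since $g=e(\chi)\bar f_0$ and $f_0$ is tame, $\mathbf T_k$ follows.

**Conclusion.** For part 1, apply $\mathbf T_k$ to the dual function of $f$ with $\varepsilon=\delta^{2^{k+1}}/2$.

For part 2, start with $\psi=0$. While $\|f-\psi\|_{U^{k+1}}>\delta$, part 1 applied to $(f-\psi)/2$ gives $\psi'$ with $\operatorname{Re}\langle f-\psi,\psi'\rangle\ge t:=\delta^C$. Replace $\psi$ by the projection of $\psi+t\psi'$ onto $\mathbb D$. This decreases $\|f-\psi\|_2^2$ by at least $t^2$, so there are at most $t^{-2}$ steps. Dimensions and Lipschitz constants only add. ∎

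## 8. Proof of Theorem B

Now let $G=\mathbb F_p^n$, and let constants depend also on $p$. Put $d=k+2$. We show that the induction of Section 5 yields two further properties.

**(d)** The structure groups of $Y$ are elementary abelian $p$-groups. Every morphism $\mathbb F_p^N\to Y_{i-1}$ lifts to $Y_i$, for all $N$ and $i$.

**(e)** If $A:\mathbb F_p^d\to G$ is a uniform affine map and $\zeta:\mathbb F_p^d\to Y$ is a uniform morphism, then $W(\pi A,\iota\zeta)\le\eta$.

Keep the notation of Section 5, and assume (d) and (e) for $Y^-$. We use the standard fact that morphisms from $\mathbb Z^N$ lift through fibrations [CGS3, Appendix A].

**Claim.** Let $\Phi_v$, for $v\in\{0,\dots,p\}^d$, be $\mathbb D$-valued vertical characters whose frequencies $\lambda_v$ and Lipschitz norms are at most $e^{M_1}$. Suppose
$$\Big|\mathbb E_{x,h}\prod_v\Phi_v(\pi(x+v\cdot h))\Big|\ge e^{-M_2}.$$
Then $\mu=\sum_vv^\alpha\lambda_v$ is resonant for every monomial $v^\alpha$ of degree $\le s$.

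*Proof.* Write $v^\alpha=v_{l_1}\cdots v_{l_s}$, with the convention $v_0=1$. Apply Cauchy–Schwarz $s$ times and then fix $z=(x,h)$. We find that
$$\Xi(y)=\prod_{v,\omega}\mathcal C^{|\omega|}\Phi_v\Big(\pi\big(x+v\cdot h+\textstyle\sum_i\omega_iv_{l_i}y_i\big)\Big)$$
has mean of modulus at least $1/B_2$ over $y\in G^s$. Put $\Xi_j(y)=\prod_\omega\mathcal C^{|\omega|}\Psi_{\mu,j_\omega}(\pi(\omega\cdot y))$. Then $\Xi=\sum_j\Xi_j\cdot(\Xi\bar\Xi_j)$.

The function $\Xi\bar\Xi_j$ depends on $O(1)$ values of the morphism $(b,b')\mapsto\pi(b\cdot y+b'\cdot z)$ on $\mathbb Z^s\times\mathbb Z^{d+1}$. It is unchanged when a $Z$-valued polynomial of degree $\le s$ is added to this morphism, because $s$-fold differences of such a polynomial are constant and multilinear in the steps. By (G3), it is a Lipschitz function of $O(1)$ values $\bar\pi(b\cdot y+b'\cdot z)$.

By corner completion in $\bar X$, each of these values is a Lipschitz function of values that each omit some $y_i$. Partitions of unity therefore approximate $\Xi\bar\Xi_j$, to any accuracy $1/B_2$, by a sum of $B_2$ products of 1-bounded functions that each omit a variable. Cauchy–Schwarz now shows that some $\Psi_{\mu,j}\circ\pi$ has $U^s$ norm at least $1/B_2$. Apply $\mathbf R_s$. ∎

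Let $\lambda$ be a standard basis frequency. For some $j$, the product $\Psi_{\lambda,j}(\pi(x+ph))\overline{\Psi_{\lambda,j}(\pi x)}$ has large mean, since $ph=0$. The claim gives $p\lambda\in\Lambda$. Hence $pK=0$.

**Most morphisms lift.** By (e) for $Y^-$, together with (4) and (5), couple $A$ with a uniform morphism $\zeta:\mathbb F_p^d\to Y^-$ so that $\sigma\zeta$ and $\pi A\bmod K$ are within $\tau$ in mean. The map $X\to X/K$ is now a finite covering. With probability at least $1-\tau$, the lift of $\sigma\zeta$ nearest to $\pi A$ preserves $(s+1)$-cubes, by (G3). Thus all but a proportion $\tau$ of these morphisms lift to $Y$.

**All morphisms lift.** Given a morphism $\zeta:\mathbb F_p^N\to Y^-$, choose a lift $\hat\zeta:\mathbb Z^N\to Y$. Then $t(x,h)=\hat\zeta(x+ph)-\hat\zeta(x)$ is a $K$-valued polynomial of degree $\le s$ in $(x,h)$. Put $l=\max(s-p+1,0)$ and
$$o(x,h,y)=\Delta_{y_1}\cdots\Delta_{y_l}t(x,h),$$
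with differences taken in $x$. We show that $\zeta$ lifts if and only if $o=0$. Note that $\Delta_{ph}=\Delta_h^p$ on $K$-valued functions.

If $\zeta$ lifts, then $t=\Delta_h^pP$ for a polynomial $P$ of degree $\le s$, so $o=0$. Conversely, suppose $o=0$. The polynomials $t_i=t(\cdot,e_i)$ then have degree $\le s-p$, and they satisfy $\Delta_j^pt_i=\Delta_i^pt_j$. Expanding in binomials gives $P$ of degree $\le s$ with $\Delta_i^pP=t_i$ for all $i$. So $\hat\zeta-P$ is $p$-periodic and is the required lift.

A nonzero $K$-valued polynomial of degree $\le s$ is nonzero on a set of density at least $2^{-s-1}$. Moreover, $o(x,h,y)$ vanishes whenever the pullback of $\zeta$ along the affine map with base $x$ and directions $h,y$ lifts. Hence $\zeta$ lifts as soon as a proportion greater than $1-2^{-s-1}$ of its affine pullbacks to $\mathbb F_p^d$ lift.

Now extend any given morphism on $\mathbb F_p^{N_0}$ to a uniformly random morphism on $\mathbb F_p^N$. Its restriction to a $d$-dimensional affine subspace that is affinely independent of $\mathbb F_p^{N_0}$ is uniform. This follows level by level from (d): a polynomial of degree $\le i$ on that subspace extends to one of degree $\le i$ vanishing on $\mathbb F_p^{N_0}$, for each $i\ge1$. Almost all subspaces are of this kind as $N\to\infty$. So some extension meets the criterion above, and the given morphism lifts. This proves (d).

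Property (e) now follows as in Step 3 of Section 5. Take $V$ to be the $K$-valued polynomials of degree $\le s$ on $\mathbb F_p^d$, and use the claim in place of the Cauchy–Schwarz estimate there.

**Conclusion.** Apply this model to the nilsequence $\psi=F\circ\pi$ from Theorem A(1). The structure groups of $Y$ have total rank $D\le\delta^{-C}$. We use two results of [CGS3].

- By Proposition 2.4 there, property (d) implies that $Y$ is *$p$-homogeneous*. This means that every morphism $\mathbb Z^N\to Y$ restricts on $\{0,\dots,p-1\}^N$ to a morphism from $\mathbb F_p^N$.
- By Theorem 1.7 there, a finite $p$-homogeneous $k$-step nilspace is the image under a fibration of a product of $p$-homogeneous filtered cyclic groups. Each has degree $\le k$ and order at most $p^k$.

Keep at most $D$ of these cyclic factors, chosen so that the maps on structure groups remain surjective. Their product $Y'$ is $p$-homogeneous and still maps to $Y$ by a fibration. Lift $\varphi$ to a morphism $\mathbb Z^n\to Y'$ and restrict it to $\{0,\dots,p-1\}^n$. This gives a morphism $\varphi':G\to Y'$ through which $\psi$ factors.

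Expand $\psi$ in characters of the abelian group $Y'$. There are at most $p^{kD}$ terms, with coefficients in $\mathbb D$. Each character composed with $\varphi'$ is $e(P)$ for a polynomial $P$ of degree $\le k$. One of these satisfies
$$|\mathbb E f\,e(-P)|\ge\tfrac12\,\delta^{2^{k+1}}p^{-kD}\ge\exp(-\delta^{-C}).\qquad∎$$
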